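\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cl}{cl}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cT{\mathcal T}
\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cY{\mathcal Y}
\def\bP{\mathbb P}\def\bG{\mathbb G}\def\bU{\mathbb U}\def\bZ{\mathbb Z}
\def\Ad{\mathbf A}\def\End{\mathcal End}\def\st{\mathrm{st}}

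\title[Manin's conjecture for quartic del Pezzo surfaces]{Hecke modifications and Manin's conjecture for quartic del Pezzo surfaces over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for every quartic del Pezzo surface with a rational point over a global function field whose constant field is larger than an absolute bound. The genus, the characteristic, the Galois action and the bad reduction are arbitrary, and only the lines are removed. In particular, surfaces of Picard rank one are included. For surfaces containing a line, such as the split surfaces studied by Das, Lehmann, Tanimoto and Tosteson, we need no condition on the constant field. The proof uses (i) a description of the surface as a moduli space of modules over a quaternion order, (ii) a double count of Hecke modifications of these modules, and (iii) a Lefschetz theorem that counts sections of a ruled surface below the Riemann--Roch range.
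\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture predicts the number of rational points of given height on a Fano variety over a global field. It originates in \cite{FMT,BM}, its leading constant is due to \cite{Pey95,BT}, and its function field form is discussed in \cite{LT26}. We recall it for the surfaces of this paper.

Let $C$ be a smooth projective geometrically connected curve of genus $g_C$ over $k=\mathbb F_q$. Let $K=k(C)$, with ring of adeles $\Ad$. Let $S$ be a smooth quartic del Pezzo surface over $K$ of Picard rank $\rho$, let $\overline S=S_{K^s}$, and let $S^\circ$ be the complement of the lines. Fix an adelic metric on $-K_S$ with values in $q^{\bZ}$, and write the associated height as $q^{\mathsf h}$. For an open and closed set $W\subset S(\Ad)$ put
\[
N_W(d)=\#\{s\in S^\circ(K)\cap W \mid \mathsf h(s)=d\}.
\]
Let $\alpha(S)$ be $\rho$ times the volume of the set of nef curve classes of anticanonical degree at most $1$, where $\Lambda=\Hom(\Pic S,\bZ)$ has covolume $1$. Let $\beta(S)=\#H^1(K,\Pic\overline S)$. The metric defines measures $\tau_v$ on the spaces $S(K_v)$, and Peyre's Tamagawa measure is
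\[
\tau=q^{2-2g_C}L^*\prod_v L_v(1,\Pic\overline S)^{-1}\tau_v,
\qquad L^*=\lim_{s\to1}(1-q^{1-s})^\rho L(s,\Pic\overline S).
\]

\begin{conj}[Manin's conjecture]\label{conj}
Suppose that $S(K)\neq\emptyset$. For every metric and every $W$ there is a periodic function $c_W$ with mean value $\alpha(S)\beta(S)\tau(W\cap S(\Ad)^{\Br})$ such that
\[
N_W(d)=(c_W(d)+o(1))\,q^dd^{\rho-1}\qquad(d\to\infty).
\]
\end{conj}

Das, Lehmann, Tanimoto and Tosteson \cite[Theorem 1.2]{DLTT} treat split surfaces defined over $\mathbb F_q$, with $C=\bP^1$. They count the curves whose classes lie in a subcone of the nef cone depending on a parameter $\epsilon$, and they assume $q^\epsilon>2^{32}$.

\subsection{Main results}

\begin{theo}\label{main}
There is an absolute constant $q_0$ with the following property. Let $S$ be a smooth quartic del Pezzo surface over $K=\mathbb F_q(C)$ with $S(K)\neq\emptyset$. Suppose that $q\geq q_0$, or that $S$ contains a line defined over $K$. Then Conjecture~\ref{conj} holds for $S$, and the period of $c_W$ divides $4$.
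\end{theo}

\begin{coro}\label{constant}
Let $S_0$ be a smooth quartic del Pezzo surface over $\mathbb F_q$, and put $S=S_0\otimes K$. Suppose that $q\geq q_0$, or that $S_0$ contains a line defined over $\mathbb F_q$. Let $e>0$ generate the group $K_{S_0}\cdot\Pic S_0$. Then the number of morphisms $C\to S_0$ of anticanonical degree at most $d$ whose image is not contained in the lines is asymptotic to
\[
e(1-q^{-e})^{-1}\alpha(S)\beta(S)\tau(S(\Ad))\,q^dd^{\rho-1}
\]
as $d\to\infty$ through multiples of $e$.
\end{coro}

For $S_0$ split and $C=\bP^1$, this is the formula of \cite{DLTT} for the entire nef cone and for every $q$.

\begin{rema}
The constant $q_0$ does not depend on $S$, on $C$ or on the characteristic. It is very large and we have not computed it. We do not prove Conjecture~\ref{conj} when $q<q_0$ and $S$ has no line over $K$.
\end{rema}

\subsection{A sketch of our proofs}

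Suppose for simplicity that $\rho=1$. Then $S$ is a moduli space of rank one modules $F$ over a maximal order in a quaternion division algebra on $\bP^1_K$. Fix one such module $E$ and a large even integer $r$. We count homomorphisms $\phi:F(-r/2)\to E$ whose reduced norm $f$, a binary form of degree $r$, has height $m$.

For fixed $F$, this is a lattice point problem. For fixed $f$, it asks for the sections of given degree of a ruled surface over the curve $D=\{f=0\}\subset C\times\bP^1$. In both problems Riemann--Roch is useful only when a certain Euler characteristic is positive. The two Euler characteristics add up to $-m+O(1)$, so the two ranges do not meet.

However, $D$ has genus about $rm$, so the gap is small compared with the genus. Section~\ref{sec:ruled} crosses it with a Lefschetz theorem on a projective bundle over the Jacobian of $D$. This needs a ruled surface without small sections over $\overline k$, and we arrange that by letting the height of $E$ grow. Summing over $f$ then gives an adelic volume, and dividing by the number of $\phi$ for a typical $F$ gives Peyre's constant. It remains to show that the modules $F$ with an unbalanced lattice are rare. Section~\ref{sec:unbalanced} does this by factoring a shortest $\phi$ into simple modifications.

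\subsection{Related works}

Feng and Hase-Liu \cite{FHL} extend \cite{DLTT} to curves of higher genus. Tanimoto \cite{Tan26a} treats certain non-constant quartic del Pezzo surfaces of Picard rank two, again in a shrunken cone and for large $q^\epsilon$. For general $S$, Tanimoto \cite{Tan26b} obtains the upper bound $o(q^{(1+\epsilon)d})$ when the characteristic is large and $q^\epsilon$ is large in terms of $S$. Split quintic del Pezzo surfaces are treated in \cite{Tan25,BFG}. For quartic surfaces over number fields see \cite{BB,BS}. We know of no earlier asymptotic formula for a quartic del Pezzo surface of Picard rank one.

Several of our tools are borrowed. The description of $S$ by parabolic bundles is classical over $\mathbb C$ \cite{Bau}. Salberger and Skorobogatov \cite{SS} used zero-cycles of large degree on a blow-up of $S$ to study weak approximation. Our Betti number bound adapts the argument of Sawin and Shusterman in the appendix to \cite{DLTT}; compare \cite{FHL}. Combining such a bound with the dimension of a singular locus follows \cite{Hoo,Saw}. Section~\ref{sec:line} counts bundles by elementary transformations, as in \cite{Yos}. The passage from torsors to Peyre's constant is due to Salberger \cite{Sal} and Peyre \cite{Pey98}.

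\section{Preliminaries}

\noindent{\bf Notation}: A place $v$ of $K$ has ring of integers $\cO_v$ and residue field $k_v$ of order $q_v$. We put $\cl(D)=\#\Pic^0(D)(k)$. The slopes of a vector bundle on a curve are its Harder--Narasimhan slopes. A bundle of bounded rank on $C$ contains a direct sum of line bundles with bounded index, and their degrees are its slopes up to $O(1)$.

Implied constants may depend on $q$, $C$, $S$ and all other fixed choices. We write $x\preceq y$ for $x\leq y+O(1)$, and $x\doteq y$ for $x=y+O(1)$. In contrast, \emph{the letter $A$ denotes a varying constant that depends only on an integer $r$}. This integer will be an absolute constant.

\subsection{Boxes}

Let $\Sigma$ be a finite set of places outside which all our data have good reduction. Let $U$ be a smooth $K$-variety with a gauge form. A \emph{box} is a set
\[
\Omega=\prod_{v\in\Sigma}\Omega_v\times\prod_{v\notin\Sigma}U(\cO_v)
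\]
with $\Omega_v\subset U(K_v)$ compact and open. We write $\vol$ for the Tamagawa measure without convergence factors. For a torus $T$, the \emph{degree} of $t\in T(\Ad)$ is the homomorphism $\chi\mapsto\log_q|\chi(t)|$ on $K$-characters. The elements of a given degree form a compact set modulo $T(K)$, so we can take means over them.

Put $\epsilon_\Sigma=\sum_{v\notin\Sigma}q_v^{-2}$. A quantity is \emph{negligible} if it is $O(\epsilon_\Sigma^{1/4})+o(1)$ as the height grows, with an $O$-constant independent of $\Sigma$ and of the box. We write $x\approx y$ if $x/y-1$ is negligible. We may always enlarge $\Sigma$ and subdivide a box. So, to prove an asymptotic formula for all boxes, it suffices to prove it with $\approx$ for small boxes.

\subsection{Sieves}

\begin{lemm}\label{sieve}
Let $\cW$ be a bundle of bounded rank on $C$ whose slopes are all $\asymp n$, where $n\to\infty$. Let $w$ be a uniformly random section satisfying a congruence condition of bounded modulus at $\Sigma$.
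\begin{enumerate}
\item Let $Z$ be a closed subscheme of the bundle of $1$-jets of $\cW$ over $C\setminus\Sigma$, defined by polynomial maps of bounded degree to line bundles of degree $O(n)$. Suppose that $Z$ contains no fiber and that its generic fiber has codimension at least two. Let $\delta_v$ be the proportion of $k_v$-points of the fiber at $v$ lying in $Z$. Then $w$ meets $Z$ with probability at most $\sum_{v\notin\Sigma,\,q_v\leq n^3}\delta_v+o(1)$.
\item For $v\notin\Sigma$ let $\sigma_v=1+O(q_v^{-1})$ be a function of $w\bmod v^2$. Then
\[
\mathbb E\prod_{q_v\leq n^3}\sigma_v=\prod_{q_v\leq n^3}\mathbb E\sigma_v+o(1).
\]
\end{enumerate}
\end{lemm}

\begin{proof}
The reduction of $w$ modulo a divisor of degree $o(n)$ prime to $\Sigma$ is exactly uniform. For (2), expand $\prod(1+(\sigma_v-1))$. Terms with at most $\sqrt n$ factors have the expected mean. The others contribute at most $2^{-\sqrt n}\prod(1+O(q_v^{-1}))=o(1)$.

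In (1) only the places with $q_v>n^3$ remain, and we follow Poonen \cite{Poo}. Take independent coordinates from a sum of line bundles of bounded index in $\cW$. Suppose first that $Z$ involves only the values of $w$. Elimination gives a nonzero polynomial $G$ of bounded degree and height $O(n)$ which vanishes on $Z$ and does not involve the last coordinate. Let $Z'$ be the locus of the other coordinates $w'$ over which $Z$ contains the whole line. It satisfies the same hypotheses. By induction on the rank, with probability $1-o(1)$ the vector $w'$ avoids $Z'$ at all large places, and $G(w')\neq0$. Then $G(w')$ has $O(n)$ zeros. At each large one the last coordinate must avoid $O(1)$ residues, which fails with probability $O(n^{-3})$.

For general $Z$, let $p$ be the characteristic and $t\in K$ a separating element. Replace $w$ by $w+w_1^p+tw_2^p$, coordinate by coordinate, with $w_1,w_2$ random of degree $\asymp n$ and small enough to preserve the distribution. For fixed $w$, the jet of this sum at a large place is a finite surjective function of the values of $(w_1,w_2)$. So the first case applies.
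\end{proof}

\subsection{Bounds on Betti numbers and on points}

We write $B(Y)$ for the sum of the compactly supported $\ell$-adic Betti numbers of $Y_{\overline k}$. Let $Y\subset\mathbb A^N$ be cut out by equations of degree at most $\delta$. Set-theoretically $N+1$ equations suffice, so \cite[Theorem 12]{Kat} gives $B(Y)\leq3(\delta+2)^{2N+1}$. B\'ezout's inequality gives
\begin{equation}\label{bezout}
\#\{y\in Y(k)\mid\dim_yY\leq e\}\leq\delta^Nq^e .
\end{equation}

\begin{lemm}\label{betti}
Let $\cW$ be a bundle on $C$ of rank at most $A$ whose slopes have absolute value $\preceq An$. Let $Y\subset\bP(\cW_K)$ be defined by forms of degree at most $A$. Let $\mathrm{Sec}$ be the variety of line subbundles of $\cW$ of degree $0$ whose generic fiber lies in $Y$. Then $B(\mathrm{Sec})\ll A^n$, and $\mathrm{Sec}$ has $O(A^nq^e)$ rational points at which its dimension is at most $e$.
\end{lemm}

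\begin{proof}
For the second claim, apply \eqref{bezout} in $H^0(\cW\otimes M^{-1})$ for each $M\in\Pic^0(C)(k)$.

For the first, write the subbundles as $M_0(\Gamma)$, with $M_0$ fixed and $\Gamma$ effective of degree $g_C$. Stratify $\Pic^0(C)$, in a way depending only on $C$, into affine varieties cut out by quadrics. We may assume that on each stratum $\Gamma$ is the common zero divisor of two sections $b_1,b_2$ of a fixed line bundle, whose coefficients are among the coordinates. A point of $\mathrm{Sec}$ over the stratum is a section $x$ of $\cW\otimes M_0^{-1}$, up to scalars, which satisfies the equations of $Y$ and has zero divisor $\Gamma$. We normalize the first nonzero coordinate of $x$, at the cost of $O(n)$ further strata.

Fix sections $s_1,s_2$ without common zeros of a line bundle of sufficiently large degree $An+O(1)$. The zero divisor of $x$ is $\Gamma$ exactly when the equations
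\[
s_jx=b_1x_{j1}+b_2x_{j2},\qquad s_jb_i=y_{ij}(x)\qquad(i,j=1,2)
\]
are solvable in sections $x_{ji}$ of a twist of $\cW$ and $y_{ij}$ of a twist of $\cW^\vee$. The solutions then form an affine space of constant dimension. So an affine bundle over each stratum is closed in an affine space of dimension $\preceq An$, with equations of degree at most $A$. Katz's bound finishes the proof.
\end{proof}

\section{Sections of ruled surfaces}\label{sec:ruled}

Let $\pi:D\to C$ be a cover of degree at most $r$ by a smooth projective integral curve, and let $V$ be a rank two bundle on $D$. A section $\sigma$ of $\bP(V)$ has a normal bundle $\cN_\sigma$, of degree $\sigma^2$. We have
\begin{equation}\label{trivial}
\#\{\sigma\mid\sigma^2\leq d\}\ll q^{\max(d,0)},
\end{equation}
uniformly in $D$ and $V$. Indeed, two such sections have intersection number at most $d$. So they are distinguished by their restrictions to a divisor of degree $\max(d,0)+O(1)$ supported at one point over a fixed place of $K$.

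Now let $D$ be geometrically connected of genus $g$, with $\deg\pi=r$. Let $s(V)$ be the least value of $\sigma^2$ over all sections defined over $\overline k$.

\begin{prop}\label{ruled}
Suppose that $0<100\nu\leq\min(g,s(V))$, that $|d-2g|\leq\nu$, and that $d\equiv\deg V\pmod 2$. Let $Z$ be an effective divisor of degree at most $\nu$. The number of sections with $\sigma^2=d$ and a prescribed restriction to $Z$ is
\[
\frac{\cl(D)\,q^{d+2-2g}}{(q-1)\,\zeta_D(2)\,\#\bP^1(Z)}\bigl(1+O(A^gq^{-\nu})\bigr).
\]
Given a divisor $Z_1$ of degree at most $\nu$, the number of these sections with $H^1(\cN_\sigma(-Z_1))\neq0$ is bounded by the same error term.
\end{prop}

\begin{proof}
Let $Q_e$ be the scheme of pairs $(M,[x])$, where $M$ is a line bundle with $\deg(V\otimes M)=e$ and $0\neq x\in H^0(V\otimes M)$. Let $Q^\circ_e$ be the open set where $x$ has no zeros. It parametrizes the sections with $\sigma^2=e$, and $\cN_\sigma=\det(V\otimes M)$. The scheme $Q_d$ is stratified by the products $\mathrm{Sym}^zD\times Q^\circ_{d-2z}$. In Steps 1--3 we assume only that $s(V)\geq d_0:=99\nu$ and $|d-2g|\leq6\nu$.

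\emph{Step 1: a Clifford bound.} For $d_0\leq e\leq3g$ we claim that
\begin{equation}\label{clifford}
h^0(V\otimes M)\preceq(e-d_0)/2 .
\end{equation}
(A sharp form over $\mathbb C$ is in \cite{CS}.) A line subbundle of $\pi_*(V\otimes M)$ of degree $a$ gives a section with $\sigma^2\leq e-2ra$. Applying this also to the Serre dual, we see that up to $O(1)$ the slopes of $\pi_*(V\otimes M)$ lie between $-(4g-e-d_0)/2r$ and $(e-d_0)/2r$. Their mean $(e-2g)/2r$ is the midpoint of this interval. By convexity their positive parts add up to at most $(e-d_0)/2+O(1)$.

\emph{Step 2: the singular locus.} Consider the locus in $Q^\circ_e$ where $h^1(\cN_\sigma)>0$ and $h^0(\cN_\sigma)=h+1$. Its dimension is at most $h+1$. If $h\geq0$, Martens' argument shows that $\cN_\sigma$ moves in a family of dimension at most $e-2h$, because the Petri map has rank at least $h^0+h^1-1$. So by \eqref{clifford} the dimension is also $\preceq e-2h+(e-d_0)/2$. Combining the two bounds, it is $\preceq e/2-d_0/6$. This holds for $h=-1$ as well.

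At a point of $Q_d$ whose underlying section has $h^1(\cN_\sigma)=0$, the scheme $Q_d$ is smooth of dimension $N=d+1-g$. The other points form a set of dimension $N'\preceq d/2-d_0/6\preceq N-13\nu$.

\emph{Step 3: the Lefschetz theorem.} For a suitable $d'=O(g)$, the scheme $Q_{d'}$ is a projective bundle over a component of $\Pic(D)$. Inside it, $Q_d$ is the locus where $x$ vanishes on a fixed reduced divisor. Over $\overline k$ this is the zero locus of $c=d'-d$ sections of line bundles of the form $\cO(1)\otimes\mathcal M_y$, where $\mathcal M$ is the Poincar\'e bundle and $y\in D$. These line bundles are ample, as in \cite{FL}. To see this, embed $V$ in a sum of two line bundles and use the ampleness of $y+\mathrm{Sym}^{j-1}D$ on $\mathrm{Sym}^jD$.

By Step 2, for large $\nu$ the scheme $Q_d$ is a complete intersection of dimension $N$ in $Q_{d'}$. Artin vanishing gives $H^i(Q_{d'})\cong H^i(Q_d)$ for $i<N$. The complex $\mathbb Q_\ell[N]$ on $Q_d$ is perverse. The cone of its map to its Verdier dual lies in perverse degrees $-1,0$ and is supported on the singular locus. Hence $H^i(Q_d)\cong H^{i+2c}(Q_{d'})(c)$ for $i>N+N'+1$.

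The variety $Q^\circ_e$ parametrizes the rank $r$ subbundles of $\pi_*V$ of a fixed degree that are stable under $k(D)$. In Pl\"ucker coordinates these conditions are quadratic. Step 1 and Lemma~\ref{betti} give $B(Q^\circ_e)\ll A^g$, and therefore $B(Q_d)\ll A^g$. Also $\cl(D)\geq(\sqrt q-1)^{2g}$. The trace formula and Deligne's bounds now yield
\begin{equation}\label{quotcount}
\#Q_d(k)=\frac{\cl(D)\,q^{d+2-2g}}{q-1}\bigl(1+O(A^gq^{-6\nu})\bigr).
\end{equation}
For bounded $\nu$ this follows from the Betti and dimension bounds alone.

\emph{Step 4: M\"obius inversion.} Let $V'\subset V$ be the subsheaf of vectors lying in the prescribed line along $Z$. We want the points of $Q_d$ for which $x$ comes from $V'$ and has no zeros in $V$. Their number is
\[
\sum_{Z'}\mu(Z')\,\#\{(M,[x])\in Q_d(k)\mid x\text{ comes from }V'\cap V(-Z')\}.
\]
We have $s(V'\cap V(-Z'))\geq99\nu$, so \eqref{quotcount} applies when $\deg Z'\leq2\nu$. The other terms involve only strata with $z>2\nu$. By Step 2 and the Betti bound they contribute $O(A^gq^{d-g-2\nu})$. The main terms give the stated formula, because
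\[
q^{-\deg Z}\prod_{w\mid Z}(1-q_w^{-1})\prod_{w\nmid Z}(1-q_w^{-2})=\frac1{\zeta_D(2)\,\#\bP^1(Z)} .
\]

Finally, suppose that $H^1(\cN_\sigma(-Z_1))\neq0$. Then $\omega_D\otimes\cN_\sigma^{-1}(Z_1)$ is effective of degree at most $2\nu$. This leaves $O(A^gq^{2\nu})$ choices for $M$. By \eqref{clifford} there are $O(A^gq^{d-g-40\nu})$ such sections.
\end{proof}

\section{Our common set up: del Pezzo surfaces as moduli spaces}

\subsection{Modules over a quaternion order}

Let $P\cong\bP^1_K$ be the pencil of quadrics containing $S\subset\bP^4$, and put $X=C\times\bP^1$. For $s\in S^\circ$, the blow-up of $S$ at $s$ is a smooth cubic surface with a conic fibration over $P$. Its singular fibers lie over an \'etale subscheme $\Theta\subset P$ of degree $5$ which does not depend on $s$. Their components are indexed by the double cover $\widetilde\Theta\to\Theta$ formed by the ten conic classes of $S$.

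Since $S$ is unirational \cite{Pie}, we can fix $s_0\in S^\circ(K)$. Over $K^s$ its conic bundle is the blow-up of a ruled surface $\bP(V_0)$ at five points, that is, at five lines in fibers of $V_0$. Let $\cA$ be the sheaf of endomorphisms of $V_0$ preserving these lines. It does not depend on which components are contracted, so it descends to a quaternion order on $P$.

An \emph{$\cA$-bundle} is a locally free right $\cA$-module of rank one, and its degree is the degree of its reduced norm. Over $K^s$ it is the same as a rank two bundle with a line $u_i$ over each point of $\Theta$. We use parabolic stability with all weights $1/2$. The objects whose destabilizing subbundle exceeds the quotient by $\gamma>0$ in parabolic degree form a substack of codimension at least $\gamma+3/2\geq2$.

\begin{prop}
The surface $S$ is a fine moduli space of stable $\cA$-bundles of degree $0$.
\end{prop}

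\begin{proof}
Let $M$ be the moduli space. Over $K^s$, after an elementary transformation, the underlying bundle of a stable object is $\cO\oplus\cO(1)$. Write $u_i=(u_{i1}:u_{i2})$. Stability means that at most one $u_{i1}$ vanishes and that no four lines lie on a subbundle $\cO$. The class of $(u_{i2}/u_{i1})_i$ modulo $H^0(\cO(1))$ identifies $M$ with the blow-up of $\bP^2$ at five points in general position. Its sixteen lines are the loci where the associated conic bundle has a section of self-intersection $-2$. A universal bundle exists over $K$, because scalars act with weight $-1$ on the determinant of cohomology.

Up to twist, $\cA$-bundles are the same as conic bundles over $P$ whose singular fibers are marked by $\widetilde\Theta$. So blowing up gives a $K$-morphism $S^\circ\to M^\circ$. An isomorphism between two of these marked conic bundles preserves the exceptional curves. It therefore descends to an automorphism of $S$ fixing all conic classes, which is the identity. Thus $S^\circ\to M^\circ$ is a monomorphism of smooth affine surfaces, hence an open immersion. Geometrically both surfaces have trivial Picard group and ten independent units, so it is an isomorphism. Finally, the lines form a normal crossings divisor of class $-4K_S$. So $S$ and $M$ are both the log canonical model of this open surface.
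\end{proof}

\subsection{Chambers}

Write $\Theta=\Theta'\sqcup J$, where $J$ is the set of closed points over which $\widetilde\Theta$ splits, and put $b=\deg\Theta'$. Choosing a section of $\widetilde\Theta$ over $J$ amounts to choosing a maximal order $\cB\supset\cA$. An $\cA$-bundle is then a pair $(F,u)$. Here $F$ is a $\cB$-bundle, and $u$ consists of a line $u_\theta$ for each $\theta\in J$, in the two-dimensional $K(\theta)$-space $F_\theta$ Morita equivalent to $F|_\theta$.

For a curve class $\alpha$, let $k_\theta$ be the degree of the norm of $\Hom(u_\theta,F_\theta/u_\theta)$, and let $-n$ be the degree of $\det R\Hom(F,F)$. Then
\[
|\alpha|:=-K_S\cdot\alpha=n+\sum_{\theta\in J}k_\theta .
\]
Changing the section at $\theta$ changes the sign of $k_\theta$. \emph{We always choose $\cB$ so that all $k_\theta\geq0$.}

In the blow-up model above, the five geometric classes that occur in the $k_\theta$ are $k_i=H-\sum_jE_j+2E_i$, up to sign. The lines are the classes $\frac14(-K_S+\sum\pm k_i)$ with an even number of minus signs. This has the following consequences.
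\begin{itemize}
\item The linear forms $n$ and $k_\theta$ are nonzero.
\item We have $b\neq1$, and $b=0$ if and only if $S$ contains a line over $K$.
\item If $b\geq2$, then $n$ is a positive combination of lines, so $n\geq0$ on the nef cone.
\end{itemize}

Fix $\epsilon>0$. We call $\alpha$ \emph{regular} if $|n|$, the $k_\theta$, and the intersection numbers of $\alpha$ with the lines are all at least $\epsilon|\alpha|$.

Let $T$ be the N\'eron--Severi torus, let $\cT\to S$ be a universal torsor, and let $\cT^\circ$ be the preimage of $S^\circ$. The variety $\cT$ has a gauge form, and $\cT(\cO_v)$ has volume $1+O(q_v^{-2})$. We fix signs so that $\vol(t\Omega)=q^{|\alpha|}\vol(\Omega)$ when $t$ has degree $\alpha$. Let $N(\Omega,\alpha)$ be the mean of $\#(\cT^\circ(K)\cap t\Omega)$ over all $t$ of degree $\alpha$. The heights of the points counted agree, up to $O(1)$, with the intersection numbers of $\alpha$. We say that these points have class $\alpha$.

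\begin{theo}\label{torsor}
Under the hypotheses of Theorem~\ref{main}, every box $\Omega\subset\cT(\Ad)$ satisfies $N(\Omega,\alpha)\ll q^{|\alpha|}$. Moreover, $N(\Omega,\alpha)\sim\vol(\Omega)q^{|\alpha|}$ as $\alpha\to\infty$ through regular classes.
\end{theo}

\subsection{Adding the lines}

In both cases of the proof we first count the modules $F$, and then the lines $u$. Let $\mathsf B$ be a smooth variety with a family of $\cB$-bundles, and let $\bU\to\mathsf B$ be the vector bundle with fiber $\bigoplus_\theta F_\theta$. Let $\bU^\st$ be the open set of vectors spanning lines that make $F$ stable. We assume that its complement has codimension at least two. For a point $y$ of $\mathsf B$, let $\delta_v(y)$ be the proportion of vectors modulo $v$ over $y$ that lie outside $\bU^\st$.

Consider a translate of a box of $\bU^\st$ whose points have class $\alpha$. After subdividing, we may assume that for each $y$ the conditions on $u$ at $\Sigma$ define a coset of a lattice. With integrality outside $\Sigma$, this lattice defines rank two bundles $\cU_\theta$ of degree $\doteq k_\theta$ on the curves $\Delta_\theta$ with function fields $K(\theta)$. We call $y$ \emph{steady} if all their slopes are at least $\epsilon|\alpha|/5$.

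\begin{lemm}\label{lines}
There are $O(q^{\sum k_\theta})$ rational points of the box over any $y$. If $y$ is steady, the number of $u$ in the coset equals its volume. Suppose also that $y$ avoids a certain proper closed subset, and that no reduction of $y$ outside $\Sigma$ has an entirely unstable fiber. Then all but a proportion $\sum_{v\notin\Sigma,\,q_v\leq|\alpha|^3}\delta_v(y)+o(1)$ of these $u$ give points of the box lying over $S^\circ$.
\end{lemm}

\begin{proof}
The three claims follow from \eqref{trivial}, Riemann--Roch and Lemma~\ref{sieve}(1) respectively.
\end{proof}

\section{Surfaces containing a line}\label{sec:line}

We prove Theorem~\ref{torsor} for $b=0$ and every $q$. The algebra $\cB$ is Azumaya on $P$, so its Brauer class is constant. It is split by $\Theta$, which has odd degree. Hence $\cB$-bundles are ordinary rank two bundles. After a twist there are two cases, according to the parity of their degree.

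In the \emph{odd case}, $F=\cO\oplus\cO(1)$. We let $\mathsf B$ be a point, and let $G=H^0(\cO(1))\cong\bG_a^2$ act by unipotent automorphisms.

In the \emph{even case}, $F$ is $\cO(1)^2$ or $\cO\oplus\cO(2)$. We let $\mathsf B$ be the space of fiberwise injective maps $x:\cO(-1)^2\to\cO^4$, with $F=\operatorname{coker}x$, and $G=\mathrm{SL}_2\times\mathrm{SL}_4$. Here $\mathsf B$ is the complement of a set of codimension two in the space of $4\times4$ matrices, and $\det x=0$ defines a line of $S$.

In both cases $\bU^\st\to S$ is a torsor under an extension of a torus by $G$. Geometrically $\bU^\st$ has only constant units and trivial Picard group, so $\bU^\st/G$ is a universal torsor. It is the only one, because $\Pic\overline S$ is a permutation module. The group $G$ is special and has Tamagawa number one. So it suffices to compare
\[
\int_{G(K)\backslash G(\Ad)}\#\{\text{rational points of }g\tilde t\,\widetilde\Omega\text{ over }S^\circ\}\,dg
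\]
with $\vol(\tilde t\,\widetilde\Omega)$, where $\widetilde\Omega$ is a box of $\bU^\st$ and $\tilde t$ lifts $t$.

\subsection{Counting the bundles}

In the odd case there is nothing to count, and $\delta_v\ll q_v^{-2}$.

In the even case $g\tilde t$ determines bundles $\cW_1,\cW_0$ on $C$ of ranks $2$ and $4$. The matrix $x$ ranges over a coset of sections of $\mathcal Hom(\cW_1^2,\cW_0)$, a bundle of degree $\doteq n$. For fixed $\cW_1$, a pair $(\cW_0,x)$ with $\det x\neq0$ is a bundle containing $\cW_1^2$ with colength $\doteq n/4$. There are $O(q^n)$ of these. With Lemma~\ref{lines} this gives the upper bound of Theorem~\ref{torsor}.

It also lets us restrict $\cW_1$, up to twist, to a finite set, with an arbitrarily small relative error. If an $x$ with $\det x\neq0$ then exists, all slopes of $\mathcal Hom(\cW_1^2,\cW_0)$ are $\succeq0$, so there are $O(q^n)$ choices of $x$. Hence we may restrict $\cW_0$ in the same way. Now all slopes are $\doteq n/16$. By Lemma~\ref{sieve}, the number of $x$ in the box is $\approx$ its volume. By the Lang--Weil bound, $\sum_{v\notin\Sigma,\,q_v\leq|\alpha|^3}\delta_v(x)$ has mean $O(\epsilon_\Sigma)$.

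\subsection{Steadiness}

By Lemma~\ref{lines}, it remains to show that for regular $\alpha$ the unsteady bundles have proportion $o(1)$. Each $g$ (and $x$) gives a rank two bundle $\cV$ on $X$ with $4c_2-c_1^2\doteq n$. In the odd case $\cV$ is a uniformly random extension of $\cO$ by a line bundle of degree $1$ on $P$ and degree $\doteq-n/2$ on $C$. If $n<0$, this extension splits. The smaller slope of $\cU_\theta$ is then the degree of the lines $u_{i1}=0$, so the bundle is steady. We may therefore assume $n\geq\epsilon|\alpha|$.

Weight bundles, taken up to twist, by $1/\#\mathrm{Aut}$. Each $\cV$ occurs with probability $O(q^{-n})$ times its weight. Consider the bundles $\cV'$ with $4c_2-c_1^2=n'$ that are extensions
\[
0\to M_1\to\cV'\to I_Z\otimes M_2\to0,
\]
where $M_1\otimes M_2^{-1}$ has bounded degree $e\geq0$ on $P$ and degree $a$ on $C$. Then $n'=4|Z|-2ea$, and $\Ext^2(I_Z\otimes M_2,M_1)=0$. By G\"ottsche's formula \cite{Got} there are $O(q^{2|Z|})$ subschemes $Z$. So the total weight is
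\begin{equation}\label{mass}
\ll q^{3|Z|-(e+1)a}=q^{3n'/4+(e/2-1)a}.
\end{equation}
Every bundle has such a presentation, with $e$ given by its generic splitting type on $P$. If $e=1$, then $a\geq-n'/2$. If $e=0$, a maximal line subbundle of the direct image on $C$ gives $a\succeq-n'/4$. Thus for $e\leq2$ the exponent in \eqref{mass} is $\preceq\max(n',3n'/4)$.

Fix a closed point $\theta\in P$. Suppose that $\bP(\cV)$ has a section over $\Delta_\theta$ with self-intersection $-\iota<0$. The elementary transformation $\cV'$ along it has $n'\doteq n-2\iota$ and $|a|\ll n$. By \eqref{trivial}, each $\cV'$ arises in $O(q^\iota)$ ways. So the bundles $\cV$ for which $e\leq2$ have probability $O(nq^{-\iota/2})$.

First take $\theta\in P(K)\setminus\Theta$. Then $e\leq2$ always holds, so we may assume $\iota\leq n/100$ at this point. Now take $\theta\in\Theta$. Then $e\leq6$, and restricting $M_1$ to the curve of the first point gives $a\preceq n/100$. So \eqref{mass} gives the same bound $O(nq^{-\iota/2})$ for $e\geq3$. Hence $\iota\leq k_\theta/2$ for all $\theta$, with probability $1-o(1)$. This proves Theorem~\ref{torsor} for $b=0$.

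\section{Hecke modifications}\label{sec:hecke}

From here until \S\ref{sec:endtorsor} we assume $b\geq2$. The generic fiber of $\cB$ is then a division algebra, so nonzero maps between $\cB$-bundles over $K$ are injective.

Put $\kappa=b/2-2$, and $\mu(F)=\frac12\deg F$. Over $\overline K$, a $\cB$-bundle has line subsheaves and quotients $I$, with parabolic degrees $\mu(I)$ on the same scale. Riemann--Roch reads
\[
\chi(I,F)=2\mu(F)-2\mu(I)-\kappa,\qquad\chi(F,I)=2\mu(I)-2\mu(F)-\kappa .
\]
Call a $\cB$-bundle $E$ of degree $0$ \emph{admissible} if $\chi(I,E)\geq0$ for all geometric line subsheaves $I\subset E$. If $(F,u)$ is stable then $F$ is admissible, since forgetting $5-b$ lines gives $2\mu(I)\leq-\frac12+\frac{5-b}2=-\kappa$.

\subsection{Two fibrations}

Let $E$ be admissible and let $r$ be a large even integer. The spaces $\Hom(F(-r/2),E)$ form a vector bundle on $S$ of rank $R=2r-2\kappa$. Let $Y_1$ be its projectivization. Let $\Quot$ be the smooth projective scheme of $\cB$-bundles $F'\subset E$ of degree $-r$. Its tangent space is $\Hom(F',E/F')$, of dimension $2r$. The reduced norm of the inclusion is a binary form $f$ of degree $r$, which gives a map $\Quot\to\bP^r$. Let $Y_2\to\Quot$ parametrize the choices of lines $u$ in $F'$.

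\begin{lemm}\label{codim}
If $r$ exceeds an absolute constant, then $Y_1$ and $Y_2$ have a common open set whose complement has codimension at least two in each.
\end{lemm}

\begin{proof}
The open set consists of the triples $(F,u,\phi)$ with $(F,u)$ stable and $f\neq0$. In $Y_1$ the values of $\phi$ at two points of $P$ are arbitrary, so $f=0$ has codimension at least two. On the unstable stratum with gap $\gamma$ we have $\dim\Ext^1(F',E)\leq\max(0,\gamma-r+c)$ for an absolute constant $c$. So its preimage in $Y_2$ has codimension at least $\min(\gamma+3/2,r-c)$.
\end{proof}

\subsection{The choice of $E$}

Let $r'\geq10^7$ be an even absolute constant for which Lemma~\ref{codim} holds. The simple quotients of $\cB$ at a point $y\in P\setminus\Theta$ form the fiber over $y$ of the conic bundle of $s_0$. The exceptional curve dominates $P$, so infinitely many of these conics are isomorphic to $\bP^1_K$. Choose general such points $y_1,\dots,y_{r'}$ and general parametrizations $\xi\mapsto L_j(\xi)$ of their conics. Put
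\[
E_\xi=\ker\Bigl(\cB\to\bigoplus_jL_j(\xi)\Bigr)(r'/2),\qquad\xi\in\bP^1 .
\]
By Lemma~\ref{codim} for $E=\cB$, the non-admissible locus has codimension at least two in the product of the conics. So $E_\xi$ is admissible for every $\xi$.

There are at most $16$ line bundles $I$ over $\overline K$ with $\chi(I,E_\xi)=0$. Each general quotient $L_j$ imposes one condition on the $r'$-dimensional space $\Hom(I,\cB(r'/2))$. So we may assume that the determinant $\vartheta_I(\xi)$ of $R\Hom(I,E_\xi)$ is a nonzero form of degree $r'$. We perform all constructions in families over the $\xi$-line. Therefore all estimates are uniform in $\xi$.

\subsection{Heights}

All families of modules below are parametrized by fixed projective $K$-varieties, which we spread out over $C$. A point over $K$ or $\overline kK$ then gives sheaves on $X$, denoted by the same letters. Maps of families extend to the models with bounded denominators at $\Sigma$. So the bad places change all degrees by $O(1)$. Over $K^s$, our varieties belong to a family of finite type over $\bZ$ depending only on $r$. Their embedding dimensions and the degrees of their equations are therefore at most $A$.

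Let $\langle F,G\rangle$ be the height attached to $\det R\Hom(F,G)$. It is additive in both variables. Let $[F,G]$ be the direct image on $C$ of $\mathcal Hom_\cB(F,G)$. The dualizing bimodule $\omega$ satisfies $\cB(-2)\subset\omega\subset\cB(3)$, and Serre duality on $P$ gives
\begin{equation}\label{serre}
\langle F,G\rangle\preceq h^0[F,G]+h^0[G,F\otimes\omega].
\end{equation}

Let $L$ be the quotient of a $\cB$-bundle by a $\cB$-bundle contained in it. Its \emph{bidegree} $D_L=(r_L,m_L)$ consists of the degree and the height of its norm. Put $D_L\cdot D_{L'}=r_Lm_{L'}+r_{L'}m_L$. For any $\cB$-bundle $F$ we have
\begin{equation}\label{pairing}
\begin{gathered}
\langle L,L'\rangle\doteq-D_L\cdot D_{L'},\qquad
\langle F,L(1)\rangle\doteq\langle F,L\rangle+2m_L,\\
\langle L,F\rangle\doteq\langle F,L\rangle+2\kappa m_L .
\end{gathered}
\end{equation}
The first identity holds because the determinant of $R\Hom(L,L')$ is the resultant. The second holds because multiplication by the linear form vanishing at $y$ has determinant $f(y)^2$. The third is Serre duality, since $L(-2)\to L\otimes\omega$ contributes the resultant of $f$ and $\Theta'$. Writing $n_F=-\langle F,F\rangle$, we deduce for $L=E/F$ that
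\begin{equation}\label{euler}
\langle F,E\rangle\doteq(r_L-\kappa)m_L-(n_F+n_E)/2 .
\end{equation}

We now fix the parameters. Let $r$ be an absolute constant that is large in terms of $r'$. Given $\alpha$, choose $E=E_\xi$ with $\xi\in\bP^1(K)$ close to a fixed point at $\Sigma$, with all $\vartheta_I(\xi)\neq0$, and with
\[
n_E\doteq n/r^{3/2}.
\]
This is possible, since $n_E$ is $4r'$ times the height of $\xi$, up to $O(1)$. For a point $s$ of class $\alpha$, let $\cW_s$ be the twist of $[F(-r/2),E]$ on which $f$ takes values in a line bundle of degree $\doteq m$. By Lemma~\ref{codim}, the identity \eqref{euler} also holds on $Y_1$. Thus $\deg\cW_s\doteq(Rm-n-n_E)/2$. We choose $m$ so that
\begin{equation}\label{parameters}
\deg\cW_s\doteq R\overline\lambda,\qquad\overline\lambda=2000\,m/r .
\end{equation}
For large $r$, the number $m$ is close to $n/2r$, and $n_E$ is close to $2m/\sqrt r$.

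\subsection{The fibers of the norm map}

Let $\cY$ be the space of pairs consisting of a point of $\cT$ and a map $\phi$ with $f\neq0$. It is a universal torsor over the common open set of Lemma~\ref{codim}. Hence $\cY=\bU^\st$, where the base $\mathsf B$ is a universal torsor $\cQ\to\Quot$.

At a geometric point $\theta$ of $\Theta'$, the order $\cB$ consists of the matrices that are triangular at $\theta$. So $f(\theta)$ is the product of two diagonal entries of $\phi$. On $\cQ$ these entries and the coefficients of $f$ become functions. We obtain an equivariant map
\[
\cQ\to\Phi=\{(f,z)\mid f|_{\Theta'}=c\,\mathrm N(z)\},
\]
where $z$ is a function on the preimage of $\Theta'$ in $\widetilde\Theta$, and $c$ is a unit. The variety $\Phi$ is an affine space. A translated box with the parameters \eqref{parameters} maps to a lattice coset in $\Phi$ with slopes $\doteq m$ and $\doteq m/2$.

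Suppose that $\phi$ is nowhere zero and has a nonzero diagonal entry at each point of $\Theta'$. Near each root of $f$ it then has the normal form $\left(\begin{smallmatrix}f&x\\0&1\end{smallmatrix}\right)$, with $x$ taken modulo $f$. The other $\phi$ form a set of codimension at least two. So the only reducible fibers of $\Quot\to\bP^r$ in codimension one lie over the hyperplanes $f(\theta)=0$. The generic fiber is the Weil restriction of a conic, which over $\overline K$ is split by Tsen's theorem. Its Picard group is then generated by $\cO(1,\dots,1)$. It follows that $\cQ\to\Phi$ is smooth at these $\phi$. Its fibers are $\bG_m$-torsors of class $\cO(1,\dots,1)$ over products of Weil restrictions of conics, with the conic replaced by $\mathbb A^1$ at the roots in $\Theta'$.

Call $f$ \emph{good at $v$} if, over $v$, the curve $f=0$ in $X$ is smooth and transverse to the closure of $\Theta$. Call it \emph{good} if this holds for all $v\notin\Sigma$. A singularity at a given point outside $\Theta$ imposes three conditions on $1$-jets, and non-transversality imposes two. So the bad jets have codimension at least two, both on $\Phi$ and on each space $\Hom(F(-r/2),E)$. We use only boxes on which $f$ is separable and prime to $\Theta$ at the places of $\Sigma$.

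Let $a=(f,z)$ be a good rational point whose fiber $\cQ_a$ meets the translated box. The curve $f=0$ has bounded singularities, while two complementary unions of geometric components would meet in $\succeq m$ points. So for large $m$ its normalization $D$ is geometrically connected, of genus $g\doteq(r-1)m$. The conic over $k(D)$ is split, by the Hasse principle.

Thus there is a rank two bundle $V$ on $D$, stable under $\End(E)|_D$, with the following property. Outside $\Sigma$, the scheme $\cQ_a/\bG_m$ is the open part of the Weil restriction of $\bP(V)$ on which sections avoid one point above each intersection of $D$ with the closure of $\Theta'$. In particular, for $v\notin\Sigma$ the volume of $\cQ_a(\cO_v)$ is
\begin{equation}\label{density}
\sigma_v(a)=(1-q_v^{-1})\prod_{w\mid v,\ w\notin\overline{\Theta'}}(1+q_w^{-1}).
\end{equation}

The order $\End(E)|_D$ has reduced discriminant of degree $\preceq5m$. So the ruled surfaces of any two bundles stable under it differ by $\preceq5m$ elementary transformations. If a section $\sigma$ corresponds to the quotient $L$, then $\mathcal Hom(E,L)$ is such a bundle, and the quotient map is a section of it without zeros outside $\Sigma$. Hence
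\begin{equation}\label{selfint}
|\sigma^2-2g-\langle E,L\rangle|\preceq5m .
\end{equation}

\begin{lemm}\label{segre}
For large $n$ we have $s(V)\geq10^6m$.
\end{lemm}

\begin{proof}
Suppose that a section over $\overline k$ has $\sigma^2<10^6m$, and let $F\subset E$ be the corresponding submodule. By \eqref{pairing} and \eqref{selfint}, $\langle F,F\rangle\succeq2rm-2\sigma^2-20m$. So \eqref{serre} gives $h^0[F,F(3)]\succeq(r-2\cdot10^6)m$.

The traces and norms of these endomorphisms lie in a space of bounded dimension. Hence one of them, $\eta$, is nilpotent and nonzero. The equations $\operatorname{tr}\eta'=\operatorname{tr}(\eta\eta')=\det\eta'=0$ impose $O(1)$ conditions and force $\eta'$ to be proportional to $\eta$. Multiplying by $f$, we obtain $\succeq(r-2\cdot10^6)m$ independent sections of $\End(E)$ twisted by the bidegree $(r+3,m)$. All are multiples of one nilpotent section $\eta_0$ with isolated zeros, of some bidegree $(i,j)$.

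We have $i\geq0$, because the norm is anisotropic over $K$. Let $f_0$ be the form with roots $y_1,\dots,y_{r'}$. Then $f_0\eta_0$ is a twisted endomorphism of $\cB$, so $j\succeq0$. Therefore the inequality $(r+4-i)(m-j)\succeq(r-2\cdot10^6)m$ gives
\[
i<3\cdot10^6,\qquad j\preceq3\cdot10^6m/r .
\]

The value of $f_0\eta_0$ at $y_l$ lies in the nilpotent line determined by $L_l(\xi)$. This line has degree $\doteq-n_E/2r'$, and $n_E/2r'$ is much larger than $j$ when $r$ is large. So the value vanishes, and $\eta_0$ is itself a twisted endomorphism of $\cB$. Being nilpotent, its value at $y_l$ lies in the same line, and it vanishes too. Thus $f_0$ divides $\eta_0$, and $i\geq r'$. This is a contradiction.
\end{proof}

\section{Unbalanced lattices}\label{sec:unbalanced}

Call a point $s$ of class $\alpha$ \emph{balanced} if all slopes of $\cW_s$ are at least $\overline\lambda/2$. Let $\lambda(s)$ be the largest degree of a line subbundle of $\cW_s$. Then $\overline\lambda\preceq\lambda(s)\preceq m/2$, since a nonzero $\phi$ has $f\neq0$.

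\begin{prop}\label{unbalanced}
The number of points of class $\alpha$ with $\lambda(s)=\lambda$ is
\[
O\bigl(A^nq^{|\alpha|+R(\overline\lambda-\lambda)+\lambda/4}\bigr).
\]
Consequently the sum of $q^{h^0(\cW_s)}$ over the unbalanced points is $O(A^nq^{|\alpha|+R\overline\lambda-\overline\lambda/4})$.
\end{prop}

The second claim follows from the first, because an unbalanced point has $h^0(\cW_s)\preceq R\lambda-\lambda/2$.

To prove the first, choose a line subbundle of degree $\lambda$. It gives a twist $F'$ of $F(-r/2)$ and a map $\phi:F'\to E$ that vanishes on no fiber of $X\to C$. Its norm takes values in a line bundle of degree $m'\doteq m-2\lambda$. We have
\begin{equation}\label{minimal}
h^0[F',E]=O(1),\qquad h:=\langle F',E\rangle-\langle F',F'\rangle\doteq n+R(\overline\lambda-\lambda).
\end{equation}
The integer invariants introduced below take polynomially many values, so we may fix them.

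\subsection{Removing vertical components}

Let $F^*\subset E$ be the subsheaf with the same generic fiber as $F'$ and with $E/F^*$ flat over $C$. It is the sheaf attached to the point of $\Quot$ defined by $\phi$. Let $(r,m^*)$ be the bidegree of $E/F^*$, and put $h^*=\langle F^*,E/F^*\rangle$.

\begin{lemm}\label{vertical}
We have $h-h^*\succeq\max(0,m'-m^*-4n_E)$. Each $F^*$, taken up to twist, arises from $O(q^{\sum k_\theta+(h-h^*)/2})$ points $s$.
\end{lemm}

\begin{proof}
Choose an absolute constant $j_0$ such that $F(j_0)$ is globally generated and has no higher cohomology for all $s$. Put $j=r/2+j_0$. Let $l$ be the colength of the direct image of $F'(j)$ in that of $F^*(j)$. We claim also that $h-h^*\succeq10\,l$.

The quantities $h-h^*$, $m'-m^*$ and $l$ are heights of Cartier divisors on a normal projective variety dominating $Y_1$ and $Y_2$. These divisors are supported off the common open set. So it suffices to compare their multiplicities along a discrete valuation ring over $\overline K$, with uniformizer $\varpi$.

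There $F^*$ is obtained from $F'$ by Langton's procedure \cite{Lan}. While $\varpi$ divides $f$, the reduction of $\phi$ has a kernel $Q$ and an image $I$, both line bundles, and we replace $F'$ by $\varpi^{-1}F'\cap E$. This enlarges $F'$ by $Q$ and lowers $m'$ by one. It lowers $h$ by
\[
\chi(Q,E)-\chi(Q,F')+\chi(F',Q)=\chi(I,E)\geq0,
\]
where we used $\mu(Q)+\mu(I)=-r$ and admissibility.

The images $I$ increase from step to step. If $N$ steps have $\chi(I,E)=0$, they all have the same image $I$. Then $I$ lifts to a subsheaf of $E/\varpi^N$, so $\varpi^N$ divides $\vartheta_I$. The $\vartheta_I(\xi)$ have total height $\preceq4n_E$. This proves the first assertion.

In the first step $\chi(I,E)\leq r+c$ for an absolute constant $c$, and so this holds in every step. A step contributes at most $h^0(Q(j))\leq\max(0,\chi(I,E)-r+c')$ to $l$, with $c'$ absolute. For large $r$ this is at most $\chi(I,E)/10$, which proves the claim.

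Finally, $s$ is determined by the generic fiber of $F^*$ and the lines $u_\theta$. The direct image of $F^*(j)$ generates a lattice in $F_\theta$. It contains the lattice given by $F'(j)$ with colength $\preceq l\deg\theta$. So $u_\theta$ has self-intersection $\preceq k_\theta+l\deg\theta$ on a ruled surface that depends only on $F^*$. Now apply \eqref{trivial}.
\end{proof}

\subsection{Factoring a modification}

Divide $\phi$ by the largest binary form that divides it. This gives a twist $F^\flat\subset E$ of $F^*$. The $K$-module $E/F^\flat$ has a unique composition series at each closed point of $P$, and its simple factors have irreducible norms. Let $(r^\flat,m^\flat)$ be its bidegree.

Consider a chain $E=F_0\supset\dots\supset F_t=F^\flat$ whose quotients $L_i=F_{i-1}/F_i$ are flat over $C$ and simple over $K$. Let $(r_i,m_i)$ be the bidegree of $L_i$, and put $h_i=\langle F_i,L_i\rangle$. By \eqref{pairing} and \eqref{euler},
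\begin{equation}\label{chain}
h^*\succeq\sum_i\bigl(h_i+m_i(r-r_i)\bigr)+m^*-m^\flat .
\end{equation}

\begin{lemm}\label{order}
The chain can be chosen so that $\langle L_i,F_{i-1}\rangle\succeq-n_i$, where $n_i=n_Er_i/(r_1+\dots+r_i)$.
\end{lemm}

\begin{proof}
We build it from the bottom. Let $F^\flat\subset F\subsetneq E$, and let $L=E/F$ have bidegree $D_L$. By \eqref{minimal}, $h^0[F,E]=O(1)$. Also $h^0[E,F\otimes\omega]\preceq h^0[E,E(3)]=O(1)$ by the Chevalley--Warning theorem, since the norm is an anisotropic quadratic map to a $k$-space of bounded dimension. So \eqref{serre} gives $\langle L,E\rangle\succeq-n_E$.

Take any composition series of $L$, with factors $G_1,G_2,\dots$ numbered from the bottom, of bidegrees $D_1,D_2,\dots$. Let $S_j\subset L$ be the saturated simple submodule with the same support as $G_j$. Multiplication by the prime ideals of $G_1,\dots,G_{j-1}$ maps a twist of $G_j$ injectively into $S_j$. Each of these ideals is generated by the corresponding norm, or at $\Theta'$ is a square root of that ideal. Therefore $\langle G_j,E\rangle\preceq\langle S_j,E\rangle+2\sum_{l<j}D_j\cdot D_l$. Summing over $j$ gives
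\[
\sum_j\bigl(\langle S_j,E\rangle+D_j\cdot(D_L-D_j)\bigr)\succeq-n_E .
\]
The $j$th term is $\doteq\langle S_j,F^+\rangle$, where $F^+/F=S_j$. So for some $j$ it is $\succeq-n_Er_{S_j}/r_L$, and we continue with $F^+$.
\end{proof}

For such a chain, \eqref{pairing} gives
\begin{equation}\label{hi}
h_i\succeq(2r_i-1)m_i-n_i .
\end{equation}
Together with \eqref{chain}, this shows that all $|h_i|$ and $m_i$ are $\preceq An$. By \eqref{pairing}, the same holds for the heights of the $F_i$ in Grothendieck's embeddings of the Quot schemes.

\begin{lemm}\label{step}
Given $F_{i-1}$ and $(r_i,m_i,h_i)$ satisfying \eqref{hi}, there are $O(A^nq^{h_i+\varepsilon_i})$ choices of $F_i$, where $\varepsilon_i=4m_i+n_i$. If $r_i\geq100$ and $m_i\geq n_i$, one can take $\varepsilon_i=306\,m_i/r_i$.
\end{lemm}

\begin{proof}
Write $L=L_i$. If $L$ is supported on $\Theta'$, there are $O(1)$ choices. Otherwise let $D\subset X$ be the integral curve defined by its norm $f$. It may be singular, or inseparable over $C$. The direct image of $\cO_D$ has one slope $\doteq0$ and $r_i-1$ slopes $\doteq-m_i$.

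The space of sections of the Quot scheme has a tangent space of dimension $\doteq h^0[F_i,L]\doteq h_i+h^0([F_i,L]^\vee)$. By Lemma~\ref{betti}, it suffices to bound the last term by $\varepsilon_i+O(1)$. We regard $[F_i,L]^\vee$ as a torsion free sheaf of rank two on $D$. By Serre duality it has a saturated subsheaf $\cH=\mathcal Hom(L,L\otimes\omega)$ of rank one. Let $\cG$ be the quotient and let $\cO'=\End(L)$. Up to bounded twists, $\cO_D(-2)\subset\cH\subset\cO'(3)$. By \eqref{hi},
\[
\chi(\cG)\preceq-h_i-\chi(\cO_D)+2m_i\preceq\chi(\cO_D)+m_i+n_i .
\]
A nonzero section embeds $\cO_D$ in $\cG$, so $h^0(\cG)\preceq m_i+n_i$. Similarly $h^0(\cO'(3))\preceq3m_i$. This proves the first bound.

Now let $r_i\geq100$ and $m_i\geq n_i$. We may assume that $m_i$ is large. If $\cG$ has a section, then $\cO_D\subset\cG$ has colength $\preceq2m_i$. Comparing with the slopes of $\cO_D$, we see that $H^0(\cG)$ spans a $K$-space of dimension at most $3$. The slopes of the direct image of $\cG$ are $\preceq2m_i/r_i$. Hence $h^0(\cG)\preceq6m_i/r_i$. Let $U\subset k(D)$ be the $K$-span of $H^0(\cO'(3))$. If $\dim U<100$, the same reasoning gives $h^0(\cO'(3))\preceq300\,m_i/r_i$, as required.

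We count the modules with $\dim U\geq100$ directly. The linear Kneser theorem \cite{BSZ} says that finite-dimensional subspaces $U_1,U$ of any field extension satisfy
\[
\dim U_1U\geq\dim U_1H+\dim UH-\dim H,
\]
where $H$ is the subfield stabilizing $U_1U$. Our $U$ contains $1$ and generates $k(D)$, so $\dim UH\geq2\dim H$ unless $U_1U=k(D)$. Hence $\dim U^j\geq\min(r_i,50j)$. For $j=\lceil r_i/50\rceil$ the direct image of $\cO'(3j)$ is therefore generically globally generated. Thus $\chi(\cO')\succeq-r_im_i/10$.

The $\cO'$-module $\mathcal Hom(F_{i-1},L)$ has rank two and Euler characteristic $\doteq h_i-2r_im_i$. So the bundle that it generates on the normalization of $D$ has degree $\preceq h_i-\frac95r_im_i$. The quotient map is a section of this bundle. The resulting section of the ruled surface has at most that self-intersection, and its generic point determines $F_i$. As in \eqref{selfint}, for fixed $f$ these ruled surfaces differ by $\preceq5m_i$ elementary transformations. There are $O(q^{(r_i+1)m_i})$ forms $f$. By \eqref{trivial} and \eqref{hi}, the number of these modules is
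\[
\ll q^{(r_i+1)m_i+\max(0,\,h_i-\frac95r_im_i+5m_i)}\ll q^{h_i}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{unbalanced}]
By the three lemmas and \eqref{chain}, the number of points with given invariants is $O(A^nq^{\sum k_\theta+h+\Xi})$, where
\[
\Xi=\sum_i\bigl(\varepsilon_i-m_i(r-r_i)\bigr)-(m^*-m^\flat)-(h-h^*)/2 .
\]
By \eqref{minimal} we must show that $\Xi\preceq\lambda/4$. If $r_1=r$ and $m_1\geq n_1$, then $\Xi\preceq306\,m/r\leq\overline\lambda/4$.

In all other cases each summand is at most $6n_i-m_i/2$. This follows from the first bound of Lemma~\ref{step} if $r_i\leq r-5$ or $m_i<n_i$, and from the second bound otherwise. We also have $\sum n_i\leq n_E(1+\log r)$. Lemma~\ref{vertical} then gives
\[
\Xi\preceq n_E(8+6\log r)-m'/2\preceq m/8-m/2+\lambda\preceq\lambda/4 .
\]
Here we used that $r$ is large and that $\lambda\preceq m/2$.
\end{proof}

\section{Manin's conjecture}

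We take $q_0$ so large that, for $q\geq q_0$, each of the finitely many expressions $A^nq^{-m/r}$ that occur tends to zero.

\subsection{Counting modifications}

\begin{prop}\label{count}
Let $q\geq q_0$. Consider the translates of a box of $\cY$ whose degree is given by $\alpha$ and \eqref{parameters}. For large $n$, the mean number of good rational points in them is at most a constant times their volume. For regular $\alpha$ it is $\approx$ their volume.
\end{prop}

\begin{proof}
We first count the good points $y$ of the corresponding box in $\cQ$. Its volume is $\asymp q^{h}$, where now $h=n+R\overline\lambda$.

\emph{Step 1: one fiber.} Fix a good $a\in\Phi(K)$. Taking the mean over the group $\bG_m$ that acts on $\cQ_a$, the count becomes $(q-1)/\cl(C)$ times a number of sections $\sigma$ of $\bP(V)$. These sections have a fixed self-intersection $d$. They lie in given congruence classes modulo a divisor $Z$ of degree $\preceq5m$.

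We have $\langle E,L\rangle\doteq-n_E-R\overline\lambda-2\kappa m$. So \eqref{selfint} gives $|d-2g|\leq5000\,m$. By Lemma~\ref{segre}, Proposition~\ref{ruled} applies with $\nu=5000\,m$. Up to a factor $1+o(1)$, each congruence class contributes
\[
\frac{\cl(D)\,q^{d+2-2g}}{\cl(C)\,\zeta_D(2)\,\#\bP^1(Z)}
=\frac{q^{1-g_C}\,q^{1-g}\,q^d}{\#\bP^1(Z)}\prod_v\Bigl((1-q_v^{-1})\prod_{w\mid v}(1+q_w^{-1})\Bigr),
\]
with the product ordered by degree. The gauge form of $\cQ_a$ is unique up to scalars, and Tamagawa measures are compatible with Weil restriction. So the right side is the volume of that congruence class. Thus the count in $\cQ_a$ is $1+o(1)$ times the volume of the fiber. The same holds if we also prescribe $\sigma$ modulo any divisor of degree at most $10m$.

\emph{Step 2: the sum over fibers.} After subdividing, the volumes of the fibers at $\Sigma$ are constant. Put $\mathfrak S(a)=\prod_{v\notin\Sigma}\sigma_v(a)$. By \eqref{density} and the Riemann hypothesis for $D$, the places with $q_v>n^3$ contribute a factor $1+o(1)$.

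Redefine $\sigma_v(a)$ to be $1$ when $a$ is not good at $v$. The good points of $\cY(\cO_v)$ have volume $1+O(q_v^{-2})$, hence so do those of $\cQ(\cO_v)$. Thus $\sigma_v$ and $\sigma_v^2$ have mean $1+O(q_v^{-2})$. By Lemma~\ref{sieve}, all but a negligible proportion of the $a$ are good, and $(\mathfrak S-1)^2$ has mean $O(\epsilon_\Sigma)+o(1)$ over the good ones. So the number of good points $y$ is $\approx$ the volume of the box in $\cQ$. With Lemma~\ref{lines}, this proves the upper bound.

From now on $\alpha$ is regular, and we verify the hypotheses of Lemma~\ref{lines} for most $y$. By the Cauchy--Schwarz inequality, a set of $a$ of density $\delta$ carries a proportion $O(\delta^{1/2})$ of the points $y$.

\emph{Step 3: small places.} Put $j=\lfloor m/r\rfloor$ and let $\deg v\leq j$. Then $a$ is uniformly distributed modulo $v$, and by Step 1 the points of each fiber are equidistributed modulo $v$. Let $\overline\delta_v(a)$ be the mean of $\delta_v$ on that fiber. By the Lang--Weil bound it has mean $O(q_v^{-2})$ over the good $a$. Applying Markov's inequality first to $a$ and then within the fibers, we get
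\[
\sum_{v\notin\Sigma,\ \deg v\leq j}\delta_v(y)\leq\epsilon_\Sigma^{1/4}
\]
outside a negligible proportion of the $y$. The same argument at one place of degree $j$ shows that a proportion $o(1)$ of the $y$ lie in any given proper closed subset.

\emph{Step 4: large places.} Let $Z_0\subset\Quot$ be the locus over which no choice of $u$ is stable. It has codimension at least two. It is cut out by at most $A$ forms $G_i$ of degree at most $A$ and height $\preceq An$.

Up to a bounded modification, $y^*T_{\Quot}$ is an extension of $y^*T_{\bP^r}$ by the direct image of $\cN_\sigma$. The slopes of $y^*T_{\bP^r}$ are $\succeq m$. Apply the last assertion of Proposition~\ref{ruled} to the pullback of a divisor of degree $j+O(1)$ on $C$. It shows that, for all but a proportion $o(1)$ of the $y$, the slopes of $y^*T_{\Quot}$ exceed $j$ by any prescribed constant.

Near such a $y$, consider the sections with the same jets of a suitable bounded order at $\Sigma$. They form a smooth variety of dimension $\doteq h$, and evaluation at any $j$ distinct points outside $\Sigma$ is smooth. So those that meet $Z_0$ at $j$ distinct points move in dimension $\preceq h-2j+j$.

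Suppose that $y\notin Z_0(K)$ meets $Z_0$ at a place $v$ of degree greater than $j$. Let $x$ be its vector of projective coordinates. Then $G_i(x)=ww_i$, where $w$ is a section with divisor $v$. Treat $x$, $w$ and the $w_i$ as $\preceq An$ unknowns over $k$. At our solution this system has dimension $\preceq h-j$. By \eqref{bezout} there are $O(A^nq^{h-j})=o(q^h)$ such $y$.

\emph{Step 5: steadiness.} Fix $a$ and $\theta\in J$. Outside $\Sigma$, the curve $D$ cuts out a reduced divisor $\Gamma$ on $\Delta_\theta$. The lattice $F_\theta$ is the modification of $E_\theta$ along the lines $\sigma|_\Gamma$, and these are equidistributed by Step 1.

Consider a section of $\bP(E_\theta)$ of self-intersection $e$ that agrees with $\sigma$ exactly on $\Gamma'\leq\Gamma$. On $\bP(F_\theta)$ it has self-intersection $\doteq e+\deg\Gamma-2\deg\Gamma'$. We have $e\succeq0$, since $E_\theta$ is a bounded modification of a fixed bundle. By \eqref{trivial}, the expected number of sections of $\bP(F_\theta)$ with self-intersection at most $-\iota$ is
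\[
\ll\sum_{\Gamma'\leq\Gamma}q^{2\deg\Gamma'-\deg\Gamma-\iota}\,q^{-\deg\Gamma'}\leq q^{o(n)-\iota}.
\]
Taking $\iota=k_\theta/2$, we see that all but a proportion $o(1)$ of the $y$ are steady. Lemma~\ref{lines} now finishes the proof.
\end{proof}

\subsection{The proof of Theorem~\ref{torsor}}\label{sec:endtorsor}

The case $b=0$ was done in Section~\ref{sec:line}, so let $b\geq2$ and $q\geq q_0$. There are no points unless $n\succeq0$. For bounded $n$, the upper bound follows from Proposition~\ref{unbalanced}.

Let $n$ be large. After subdividing $\Omega$, choose a box of $\cY$ over it whose fibers at $\Sigma$ are lattice cosets of constant volume, on which $f$ is separable and prime to $\Theta$. Over a point of $\cT(K)\cap t\Omega$, the integral maps $\phi$ then form a coset of volume $\mathsf v\asymp q^{R\overline\lambda}$. If the point is balanced, the coset has exactly $\mathsf v$ rational elements. By Lemma~\ref{sieve}, all but a negligible proportion of them are good.

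By Proposition~\ref{unbalanced}, there are $o(q^{|\alpha|})$ unbalanced points, and they carry $o(\mathsf vq^{|\alpha|})$ maps $\phi$ in total. The translated box of $\cY$ has volume $\approx\mathsf v\vol(\Omega)q^{|\alpha|}$. Dividing the two statements of Proposition~\ref{count} by $\mathsf v$ proves the theorem. \qed

\subsection{Peyre's constant and the proofs of the main theorems}

Let $\Lambda_T\subset\Lambda$ be the group of degrees of elements of $T(\Ad)$, and let $T^1$ be the subgroup of degree zero. Let $\mathrm{Sha}$ be the kernel of $H^1(K,T)\to\prod_vH^1(K_v,T)$. Give $T(\Ad)$ the measure
\[
q^{6-6g_C}(L^*)^{-1}\prod_vL_v(1,\Pic\overline S)\,|\omega_T|_v,
\]
where $\omega_T$ is an invariant gauge form. We use two standard facts. The first is Ono's formula, in the form proved for function fields by Oesterl\'e \cite{Oes}:
\[
\vol(T^1/T(K))=[\Lambda:\Lambda_T]\,\beta(S)/\#\mathrm{Sha}.
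\]
The second is descent \cite{CTS}, combined with the Poitou--Tate sequence for $T$. Each point of $S(K)$ lifts to exactly one universal torsor, and only finitely many universal torsors have adelic points. A point of $S(\Ad)$ lifts to exactly $\#\mathrm{Sha}$ of them if it lies in $S(\Ad)^{\Br}$, and to none otherwise.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a universal torsor $p:\cT\to S$. The set $W\cap p(\cT(\Ad))$ is a finite disjoint union of sets $p(\Omega)$, where each $\Omega$ is a box with two properties. First, the fibers of $\Omega\to p(\Omega)$ are orbits of a compact open subgroup $U\subset T(\Ad)$. Second, the tautological trivialization of $p^*K_S$ has constant norm on $\Omega$.

There is then an integer $c$ such that the points of class $\alpha$ have $\mathsf h=|\alpha|+c$, and $\vol(\Omega)=q^c\vol(U)\tau(p(\Omega))$. The number of points of $S^\circ(K)\cap p(\Omega)$ that lift to $\cT$ and have class $\alpha$ is $\vol(T^1/T(K))N(\Omega,\alpha)/\vol(U)$. By Theorem~\ref{torsor}, this is always $O(q^{|\alpha|})$. For regular $\alpha$ it is asymptotic to
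\[
\frac{[\Lambda:\Lambda_T]\,\beta(S)}{\#\mathrm{Sha}}\,\tau(p(\Omega))\,q^{|\alpha|+c}.
\]

The effective cone is generated by the Galois orbits of lines. So only classes within bounded distance of the nef cone contribute. Among those with $|\alpha|+c=d$, there are $O(\epsilon d^{\rho-1})$ irregular classes for large $d$. The number of nef classes in $\Lambda_T$ with $|\alpha|+c=d$ is $(c_0(d)+o(1))d^{\rho-1}$, where $c_0$ is periodic with mean $\alpha(S)/[\Lambda:\Lambda_T]$.

Each element of $\Pic S$ defines a cocharacter of $T$ through the intersection form, and so an element of $\Lambda_T$. Hence the period of $c_0$ divides every element of $K_S\cdot\Pic S$, and in particular it divides $4$. Let $\epsilon\to0$, and sum over the boxes and the torsors. The sets $p(\Omega)$ cover $W\cap S(\Ad)^{\Br}$ exactly $\#\mathrm{Sha}$ times, which gives the stated mean value.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{constant}]
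The surface $S_0$ has a rational point by the Chevalley--Warning theorem. Take the metric given by the constant model. All heights are multiples of $e$, and the period divides $e$ by the preceding proof. Every class in $\Br(S)/\Br(K)$ comes from $S_0$, and so evaluates to zero on each $S_0(\cO_v)$. Thus $S(\Ad)^{\Br}=S(\Ad)$. It remains to sum Theorem~\ref{main} over the heights up to $d$.
\end{proof}

\begin{thebibliography}{DLTT25}

\bibitem[BSZ18]{BSZ} C. Bachoc, O. Serra and G. Z\'emor, \emph{Revisiting Kneser's theorem for field extensions}, Combinatorica 38 (2018).

\bibitem[BM90]{BM} V. Batyrev and Yu. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990).

\bibitem[BT98]{BT} V. Batyrev and Yu. Tschinkel, \emph{Tamagawa numbers of polarized algebraic varieties}, Ast\'erisque 251 (1998).

\bibitem[Bau91]{Bau} S. Bauer, \emph{Parabolic bundles, elliptic surfaces and $SU(2)$-representation spaces of genus zero Fuchsian groups}, Math. Ann. 290 (1991).

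\bibitem[BFG26]{BFG} C. Bernert, L. Faisant and J. Glas, \emph{Motivic counting of curves on split quintic del Pezzo surfaces}, arXiv:2603.27668.

\bibitem[BB11]{BB} R. de la Bret\`eche and T. Browning, \emph{Manin's conjecture for quartic del Pezzo surfaces with a conic fibration}, Duke Math. J. 160 (2011).

\bibitem[BS19]{BS} T. Browning and E. Sofos, \emph{Counting rational points on quartic del Pezzo surfaces with a rational conic}, Math. Ann. 373 (2019).

\bibitem[CS01]{CS} J. Cilleruelo and I. Sols, \emph{The Severi bound on sections of rank two semistable bundles on a Riemann surface}, Ann. of Math. 154 (2001).

\bibitem[CTS87]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. 54 (1987).

\bibitem[DLTT25]{DLTT} R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, \emph{Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces}, with an appendix by W. Sawin and M. Shusterman, arXiv preprint (2025).

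\bibitem[FHL26]{FHL} E. Feng and M. Hase-Liu, preprint (2026); see the account in \cite[\S1.3 and \S2.3]{Tan26a}.

\bibitem[FMT89]{FMT} J. Franke, Yu. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem[FL81]{FL} W. Fulton and R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981).

\bibitem[G\"ot90]{Got} L. G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. 286 (1990).

\bibitem[Hoo91]{Hoo} C. Hooley, \emph{On the number of points on a complete intersection over a finite field}, with an appendix by N. Katz, J. Number Theory 38 (1991).

\bibitem[Kat01]{Kat} N. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).

\bibitem[Lan75]{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

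\bibitem[LT26]{LT26} B. Lehmann and S. Tanimoto, \emph{Geometric Manin's conjecture in characteristic $p$}, arXiv:2601.09227.

\bibitem[Oes84]{Oes} J. Oesterl\'e, \emph{Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$}, Invent. Math. 78 (1984).

\bibitem[Pey95]{Pey95} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).

\bibitem[Pey98]{Pey98} E. Peyre, \emph{Terme principal de la fonction z\^eta des hauteurs et torseurs universels}, Ast\'erisque 251 (1998).

\bibitem[Pie12]{Pie} M. Pieropan, \emph{On the unirationality of del Pezzo surfaces over an arbitrary field}, master's thesis (2012).

\bibitem[Poo03]{Poo} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. 118 (2003).

\bibitem[Sal98]{Sal} P. Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque 251 (1998).

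\bibitem[SS91]{SS} P. Salberger and A. Skorobogatov, \emph{Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. 63 (1991).

\bibitem[Saw21]{Saw} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. 170 (2021).

\bibitem[Tan25]{Tan25} S. Tanimoto, \emph{The spaces of rational curves on del Pezzo surfaces via conic bundles}, arXiv:2506.18239.

\bibitem[Tan26a]{Tan26a} S. Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations}, arXiv:2608.28471.

\bibitem[Tan26b]{Tan26b} S. Tanimoto, \emph{On the linear growth conjecture for del Pezzo fibrations}, arXiv:2612.11080.

\bibitem[Yos94]{Yos} K. Yoshioka, \emph{The Betti numbers of the moduli space of stable sheaves of rank $2$ on $\bP^2$}, J. Reine Angew. Math. 453 (1994).

\end{thebibliography}

\end{document}
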